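# The Morita classification of blocks of symmetric groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the $p$-blocks of symmetric groups up to Morita equivalence over a complete discrete valuation ring. With one exception, two blocks are Morita equivalent only if they are linked by Scopes equivalences and the sign twist. This proves two conjectures of Sambale and gives the number of Morita classes for every prime and weight. For odd $p$ we obtain the same classification over fields, and we extend it to Hecke algebras of type $A$ of quantum characteristic $e\ge3$.

## 1. Introduction

Let $\mathcal O$ be a complete discrete valuation ring of characteristic $0$ with algebraically closed residue field of characteristic $p$. All Morita equivalences are linear over the coefficient ring.

A block of a symmetric group is labelled by a $p$-core and a weight $w$. Blocks of equal weight are derived equivalent [CR]. There are two general sources of Morita equivalences. One is the Scopes equivalences [Sc], extended to $\mathcal O$ in [Pu] and to Hecke algebras in [Jo]. The other is the sign twist, which conjugates the core. Call two blocks **related** if they have the same weight and one is Scopes equivalent to the other or to its conjugate.

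**Previous results.** Richards [Ri, Corollary 3.10] counted the classes of related blocks. His count shows that the number $M(p,w)$ of Morita classes of weight $w\ge1$ satisfies
$$M(p,w)\le \frac1{2p}\binom{wp}{p-1}+\frac12\binom{\lfloor wp/2\rfloor}{\lfloor p/2\rfloor}.\tag{1}$$
Sambale [Sa] studied whether this bound is sharp. He verified equality by computer in the following cases:

- $w=2$ and $p\le11$;
- $w=3$ and $p=5,7$;
- $p=3$ and $w\le15$;
- $p=2$ and either $3\ne w\le28$ or $w=32$.

He conjectured equality for $w=2$ [Sa, Conjecture 1.1], and for $p\le3$ apart from $M(2,3)=2$ [Sa, Conjecture 1.2]. He checked the exceptional equivalence by computer over $\mathbb F_2$. He also obtained $496\le M(5,4)\le507$ and $1278\le M(5,5)\le1298$. I know of no later improvement.

**New results.**

**Theorem A.** *Two $p$-blocks of symmetric groups over $\mathcal O$ are Morita equivalent if and only if they are related, with one exception: for $p=2$ and $w=3$, the Scopes classes of the cores $(1)$ and $(2,1)$ form a single Morita class. Thus (1) is an equality for all $(p,w)\neq(2,3)$, and $M(2,3)=2$.*

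**Theorem B.** *Let $F$ be any field and let $\xi\in F^\times$ have finite quantum characteristic $e\ge3$. For blocks $B$ of $\mathcal H_{F,\xi}(S_n)$ and $B'$ of $\mathcal H_{F,\xi}(S_{n'})$, the following are equivalent:*

1. *$B$ and $B'$ are Morita equivalent;*
2. *their decomposition matrices agree up to permutations of rows and columns;*
3. *$B$ and $B'$ are related.*

*The implication $2\Rightarrow3$ also holds for $e=2$ in every weight other than $3$.*

Taking $\xi=1$ covers symmetric groups over fields of odd characteristic. For $p=2$ we obtain the Morita classification over $\mathcal O$ only.

**Method.** We use the bead movement notation of Chuang, Miyachi and Tan [CMT]. They describe a partition $\lambda$ of weight $w$ by the positions and crossings of its $w$ bead movements. They attach to it $w$ partitions $\lambda_H$, each obtained by unwrapping a rim hook $H$ and wrapping it on elsewhere. For generic $\lambda$ these span a parallelotope that determines a row of the decomposition matrix in characteristic $0$.

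Similar rewrappings appear here, without genericity. The support of any vector in the column space contains, together with $\lambda$, some rewrapping $\lambda_H$ for each $H$. The smallest supports turn out to be the simplices $\{\lambda\}\cup\{\lambda_H\}$. From them we recover the labels of the rows (§3), and then the relative positions of the bead movements (§§4–5). Section 6 treats the exception. Sections 7–8 prove $1\Rightarrow2$ over a field by a deformation argument.

## 2. Bead movements and decomposition matrices

The number of rows of the decomposition matrix determines $w$, and for $w\le1$ there is only one Scopes class. So in §§2–5 we fix $e\ge2$ and a block $B$ of weight $w\ge2$.

### The abacus

Display $\lambda$ with beads at the positions $\lambda_i-i$. Label the runners $1,\dots,e$ in any order. Let $\theta_a$ be the first empty position on runner $a$ of the core. The *highest* and *lowest* runners are those with the largest and smallest $\theta_a$.

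The $e$-quotient identifies the partitions in $B$ with the set $\mathcal P$ of $e$-multipartitions $\lambda=(\lambda^1,\dots,\lambda^e)$ of $w$. Conjugation replaces $\theta_a$ by $e-1-\theta_a$ and $\lambda$ by its componentwise conjugate $\lambda^{\mathsf t}$.

Richards' criterion [Ri, §3] can be stated as follows. Two blocks of weight $w$ are Scopes equivalent if and only if their runners can be labelled so that the numbers $\theta_a+ie$ induce the same order on
$$\mathcal I=\{(a,i):1\le a\le e,\ 0\le i<w\}.$$

A node $x$ of $\lambda^a$ with content $c(x)$ records a bead movement between the positions $q(x)-e$ and $q(x):=\theta_a+e\,c(x)$. Let $q^+(\lambda)$ and $q^-(\lambda)$ be the largest and smallest $q(x)$. The $e$-sign of $\lambda$ is
$$\delta(\lambda)=(-1)^{\kappa(\lambda)}\prod_a\prod_{x\in\lambda^a}(-1)^{\#\{c\ne a\,:\,\theta_c>q(x)\}}.\tag{2}$$
Here $\kappa(\lambda)$ counts the *crossings*: pairs of nodes $\{x,y\}$ in different components with $|q(x)-q(y)|<e$.

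To see (2), add the nodes one at a time. The leg length at $x$ counts the beads strictly between $q(x)-e$ and $q(x)$. Each other runner $c$ has one position there. It is occupied in the core exactly when $\theta_c>q(x)$, and its state is changed by each earlier node of $\lambda^c$ crossing $x$.

Let $R_a$ and $C_a$ be the elements of $\mathcal P$ with $a$-th component $(w)$ and $(1^w)$. Note that $R_a$ is the only element with $q^+=\theta_a+(w-1)e$. The symbol $\unlhd$ denotes dominance of the partitions in $B$.

**Lemma 2.1.**

(a) *If $\lambda\unlhd\mu$, then $q^+(\lambda)\le q^+(\mu)$ and $q^-(\lambda)\le q^-(\mu)$.*

(b) *If $u$ is the lowest runner and $q^-(\lambda)>\theta_u$, then $\lambda$ is $e$-regular.*

*Proof.* (a) The bead positions of $\mu$ majorise those of $\lambda$. Hence, for convex $\phi$, the sum $\sum_x(\phi(q(x))-\phi(q(x)-e))$ is at least as large for $\mu$ as for $\lambda$. For $\phi(z)=\max(z-m,0)$ the sum is nonnegative, and is zero exactly when $q^+\le m$. For $\phi(z)=\max(m-e-z,0)$ it is nonpositive, and is zero exactly when $q^-\ge m$.

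(b) All positions up to $\theta_u-e$ are occupied, and all later positions on runner $u$ are empty. So no gap is followed by $e$ consecutive beads. ∎

Call $\lambda,\mu\in\mathcal P$ **neighbours** if $\mu$ is obtained by unwrapping a rim hook from one component of $\lambda$ and wrapping a rim hook of the same size onto a different component. Two beads then move equal distances in opposite directions, so neighbours are comparable under dominance.

For $a\ne b$ and $1\le k\le w$, let $R_b^{a,k}$ have components $(k)$ at $a$ and $(w-k)$ at $b$. It is a neighbour of $R_b$, and Lemma 2.1(a) gives
$$R_b\lhd R_b^{a,k}\iff\theta_a+(k-1)e>\theta_b+(w-1)e.\tag{3}$$

### Standard facts

Write $d_{\lambda\nu}=[S^\lambda:D^\nu]$ for $e$-regular $\nu$, and $\mathsf p_i$ for the power sum symmetric functions.

**(F1)** We have $d_{\nu\nu}=1$, and $d_{\lambda\nu}\ne0$ implies $\lambda\unlhd\nu$. Conjugate blocks have the same decomposition matrix, with rows matched by conjugation [Ma].

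**(F2)** Identify partitions with Schur functions. The columns of the decomposition matrices of all blocks then span $\mathbb Q[\mathsf p_i:e\nmid i]$. See [LLT, Ar], and [Ma, Chapter 6] for independence of the field.

**(F3)** By the Jantzen–Schaper formula [JM], there are integers $J_{\lambda\mu}$ such that, for $e$-regular $\nu\neq\lambda$,
$$d_{\lambda\nu}\ne0\iff\sum_{\mu\rhd\lambda}J_{\lambda\mu}d_{\mu\nu}\ne0.$$
The number $J_{\lambda\mu}$ has one summand for each way of obtaining the partition $\mu$ by moving a rim hook of the partition $\lambda$. That summand is nonzero exactly when $e$ divides the size of the hook. For neighbours there is exactly one nonzero summand, so $J_{\lambda\mu}\ne0$.

**(F4)** Let $e\ge3$. Suppose a node of the partition $\lambda$ has hook length divisible by $e$, and its row and its column each contain a hook length not divisible by $e$. Then $S^\lambda$ is reducible [Ly, Theorem 5.2].

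If $t$ is the highest runner, then $S^{R_t}$ is simple, by (F1) and Lemma 2.1(a). For the other runners, apply (F4) to the bead at $\theta_b+(w-1)e$ and the gap at $\theta_b-e$. This gives:
$$\text{if $e\ge3$, $b\ne t$ and $S^{R_b}$ is simple, then }\theta_c>\theta_b+(w-1)e\text{ for all }c\ne b.\tag{4}$$

**Lemma 2.2.** *Let $\lambda\lhd\mu$ be neighbours, and suppose that every partition in $B$ dominating $\lambda$ is $e$-regular. Then there is a chain $\lambda=\nu_0\lhd\nu_1\lhd\dots\lhd\nu_r=\mu$ with all $d_{\nu_i\nu_{i+1}}\ne0$.*

*Proof.* Let $D$ be the unitriangular submatrix indexed by $\{\nu:\nu\rhd\lambda\}$. Let $J$ be the row vector $(J_{\lambda\nu})$, and put $y=JD$. By (F3), $y_\nu\ne0$ implies $d_{\lambda\nu}\ne0$. Now $J=y\sum_{j\ge0}(1-D)^j$, and its $\mu$-entry is nonzero. ∎

### The column space

Consider real symmetric functions in alphabets $X_1,\dots,X_e$. The products $s_\lambda=\prod_as_{\lambda^a}[X_a]$, for $\lambda\in\mathcal P$, form an orthonormal basis of the degree $w$ part $\Gamma$. Write $f_\lambda=\langle f,s_\lambda\rangle$.

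Let $\varepsilon_1,\dots,\varepsilon_e$ be the standard basis of $\mathbb R^e$, with sum $\mathbf 1$. Put $\mathsf p_k(v)=\sum_av_a\mathsf p_k[X_a]$ and
$$L=\{f\in\Gamma:\mathsf p_k(\mathbf 1)^\perp f=0\text{ for all }k\ge1\}.$$
By the Murnaghan–Nakayama rule, $f\in L$ means that for every $k\ge1$ and every multipartition $\nu$ of $w-k$,
$$\sum_\mu(-1)^{\operatorname{leg}(\mu/\nu)}f_\mu=0.\tag{5}$$
The sum is over all ways of wrapping a $k$-hook onto a component of $\nu$.

The sign of the corresponding $ke$-hook is $\delta(\mu)\delta(\nu)(-1)^{\operatorname{leg}(\mu/\nu)}$. So (F2) says that the *signed columns* $\sum_\lambda\delta(\lambda)d_{\lambda\nu}s_\lambda$ form a basis of $L$. For symmetric groups this is the theorem of Osima used in [Sa].

Suppose now that $B'$ has the same decomposition matrix as $B$, with rows matched by $\sigma:\mathcal P\to\mathcal P$. Primes will denote data attached to $B'$. The signed permutation
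$$g:s_\lambda\mapsto\delta(\lambda)\delta'(\sigma\lambda)s_{\sigma\lambda}\tag{6}$$
carries signed columns to signed columns. Therefore it preserves $L$.

## 3. The symmetries of $L$

A linear map $A$ of $\mathbb R^e$ induces the substitution $\hat A:\mathsf p_k(v)\mapsto\mathsf p_k(Av)$ on $\Gamma$. This construction respects products and adjoints.

Let $\pi$ be the orthogonal projection onto $\mathbf 1^\perp$, and let $E_b$ set the $b$-th coordinate to zero. Then $\hat\pi$ is the orthogonal projection onto $L$, and $\hat E_b$ is the orthogonal projection onto the span of the $s_\lambda$ with $\lambda^b=\varnothing$. Moreover,
$$\hat E_b:L\to\operatorname{span}\{s_\lambda:\lambda^b=\varnothing\}\text{ is bijective, with inverse }X_c\mapsto X_c-X_b.\tag{7}$$

Let $\Omega(v)$ be the degree $w$ part of $\exp\sum_k\mathsf p_k(v)/k$. Then $\hat A\Omega(v)=\Omega(Av)$. The Cauchy identity and the hook-content formula give
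$$\langle\Omega(v),s_\lambda\rangle=\prod_a\prod_{x\in\lambda^a}\frac{v_a+c(x)}{h(x)},\tag{8}$$
where $h(x)$ is the hook length. In particular, $\Omega(\varepsilon_a)=s_{R_a}$ and $\Omega(-\varepsilon_a)=(-1)^ws_{C_a}$. For $a\ne b$, put
$$v_{ab}=\Omega(\varepsilon_a-\varepsilon_b)=\sum_{j=0}^w(-1)^js_{(w-j)}[X_a]\,s_{(1^j)}[X_b]\in L,$$
and let $\Sigma_{ab}\subset\mathcal P$ be its support.

**Proposition 3.1.** *Every nonzero $f\in L$ has support of size at least $w+1$. Equality holds only for multiples of the $v_{ab}$.*

*Proof.* The operator $\sum_{k,a}\mathsf p_k[X_a]\mathsf p_k[X_a]^\perp$ acts on $\Gamma$ as $w$. Expanding $\sum_k\mathsf p_k(\mathbf 1)\mathsf p_k(\mathbf 1)^\perp f=0$ therefore gives
$$wf_\lambda=\sum_{\mu\text{ a neighbour of }\lambda}\pm f_\mu.$$
So an element $\lambda$ with $|f_\lambda|$ maximal has at least $w$ neighbours in the support $\Sigma$.

Suppose $|\Sigma|=w+1$. Then all nonzero coefficients have the same absolute value, and hence any two elements of $\Sigma$ are neighbours.

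Fix $\lambda\in\Sigma$. Its components have $w$ rim hooks in total. For each such hook $H$, relation (5) for $\lambda\setminus H$ gives another element $\lambda_H\in\Sigma$, obtained by rewrapping $H$. Since $\lambda_H$ is a neighbour of $\lambda$, the hook moves from a *source* component to a different *target* component. Thus $\lambda_H$ determines $H$, and $\Sigma=\{\lambda\}\cup\{\lambda_H\}$.

We claim that the unordered pair $\{\text{source},\text{target}\}$ is independent of $H$. Suppose it differs for $H$ and $H'$. The neighbours $\lambda_H$ and $\lambda_{H'}$ differ in exactly two components. So the two pairs share a component, in which $\lambda_H$ and $\lambda_{H'}$ agree. This component cannot be a source for one hook and a target for the other, by size. It cannot be the source for both, since $H\ne H'$. So $H$ and $H'$ have the same target and the same size.

The pair of any other hook differs from that of $H$ or that of $H'$. Hence all hooks have the same target and the same size, which must be $1$. Then $\Sigma$ consists of the multipartitions obtained from $w+1$ one-node components by deleting one of them. Relation (5) with $k=1$ gives $f_\mu+f_{\mu'}=0$ for all distinct $\mu,\mu'\in\Sigma$. This is impossible because $|\Sigma|\ge3$, and the claim follows.

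All elements of $\Sigma$ are therefore concentrated in two components $a,b$. Being neighbours, they have distinct sizes in component $a$. So exactly one $\mu\in\Sigma$ has $\mu^b=\varnothing$. Applying the discussion above to $\mu$ shows that the hook lengths of $\mu^a$ are $1,\dots,w$. Thus $\mu^a$ is a hook with one removable node, and $\mu$ is $R_a$ or $C_a$. By (7), $f$ is a multiple of $v_{ab}$ or $v_{ba}$. ∎

**Proposition 3.2.** *Let $e\ge3$. Let $g$ be a signed permutation of the $s_\lambda$ that preserves $L$, and whose underlying permutation $\sigma$ fixes every $R_a$ and $C_a$. Then $g=\pm1$.*

*Proof.* Put $\tau=1/e$ and $n_a=\pi\varepsilon_a=\varepsilon_a-\tau\mathbf 1$.

*Step 1: $g$ commutes with every $\hat E_a$.* Since $g$ commutes with $\hat\pi$, it fixes $\Omega(n_a)$ and $\Omega(-n_a)$ up to sign. So
$$m_a(\lambda)=|\langle\Omega(n_a),s_\lambda\rangle\langle\Omega(-n_a),s_\lambda\rangle|$$
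is $\sigma$-invariant. By (8), it is nonzero and
$$\frac{m_a(\lambda)}{m_b(\lambda)}=\frac{\rho(\lambda^a)}{\rho(\lambda^b)},\qquad\text{where }\rho(\alpha)=\prod_{x\in\alpha}\frac{c(x)^2-(1-\tau)^2}{c(x)^2-\tau^2}.$$
Over a diagonal hook with contents $-l,\dots,r$, the product telescopes to
$$\frac{(r+1-\tau)(l+1-\tau)}{(r+\tau)(l+\tau)},$$
which exceeds $1$ since $\tau<1/2$. Hence $\rho(\alpha)\ge1$, with equality only for $\alpha=\varnothing$.

Fix $a\ne b$. The set $Y=\{\lambda:\rho(\lambda^a)\le\rho(\lambda^b)\}$ is $\sigma$-stable. If $f\in L$ does not involve $X_a$, it is supported in $Y$. Conversely, if $f\in L$ is supported in $Y$, then $\hat E_bf$ does not involve $X_a$, and by (7) neither does $f$.

So $g$ preserves the space of elements of $L$ not involving $X_a$. The union of their supports is $\{\lambda:\lambda^a=\varnothing\}$: apply (8) to a vector $v\in\mathbf 1^\perp$ with $v_a=0$ and all other coordinates non-integral. Thus $\sigma$ preserves this set, which proves Step 1.

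*Step 2.* Replace $g$ by $-g$ if necessary, so that it fixes $\Omega(\varepsilon_1)$. The algebraic set
$$\mathcal V=\{v\in\mathbf 1^\perp:g\Omega(v)=\Omega(v)\}$$
contains $n_1$. By Step 1 it is stable under each map $\pi E_a:v\mapsto v-v_an_a$. This map divides the $a$-th coordinate by $e$. So if $v\in\mathcal V$ and $v_a\ne0$, then $\mathcal V$ contains infinitely many points of the line $v+\mathbb Rn_a$, and hence the whole line.

All coordinates of $n_1$ are nonzero, so the condition $v_a\ne0$ is dense in any affine subspace through $n_1$. By induction on $a$, the set $\mathcal V$ contains $n_1+\operatorname{span}(n_1,\dots,n_a)$. Hence $\mathcal V=\mathbf 1^\perp$.

If $gs_\lambda=\pm s_\mu$, the polynomials (8) for $\lambda$ and $\mu$ therefore agree on $\mathbf 1^\perp$ up to this sign. Since $e\ge3$, the coordinates $v_a$ are pairwise non-proportional there. By unique factorisation, $\lambda^a$ and $\mu^a$ have the same multiset of contents for every $a$. So $\lambda=\mu$ and the sign is $+$. ∎

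## 4. Recovering the block when $e\ge3$

We prove $2\Rightarrow3$ of Theorem B for $e\ge3$. Let $\sigma$ and $g$ be as in (6). By Proposition 3.1, $\sigma$ permutes the sets $\Sigma_{ab}$.

### The case $(e,w)=(3,2)$

Call $\Sigma_{ab}$ *coherent* if $\delta(\lambda)\langle v_{ab},s_\lambda\rangle$ has constant sign on it. The bijection $\sigma$ carries coherent sets of $B$ to those of $B'$.

Label the runners so that $\theta_1<\theta_2<\theta_3$, and call a pair $a<b$ *near* if $\theta_b-\theta_a<e$. There are four classes of related blocks, and (2) gives the following table.

| Near pairs | Coherent sets |
|---|---|
| none | $\Sigma_{12},\Sigma_{21},\Sigma_{23},\Sigma_{32}$ |
| $12$ | $\Sigma_{12},\Sigma_{23}$, which are disjoint |
| $12,23$ | $\Sigma_{12},\Sigma_{23},\Sigma_{13}$ |
| $12,23,13$ | $\Sigma_{13},\Sigma_{31}$, which intersect |

So the decomposition matrix distinguishes the four classes.

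### The general case

Now let $(e,w)\ne(3,2)$. Each $R_a$ and $C_a$ lies in $e-1$ of the sets $\Sigma_{bc}$. Any other element lies in at most one of them if $w\ge3$, and in at most two if $w=2$. So $\sigma$ permutes the elements $R_a,C_a$.

Join two of these elements if they lie in a common $\Sigma_{bc}$. The edges are the pairs $\{R_a,C_b\}$ with $a\ne b$, so the graph is connected and bipartite. After conjugating $B'$ if necessary and relabelling its runners, we may therefore assume that $\sigma$ fixes every $R_a$ and $C_a$. Proposition 3.2 then gives
$$\sigma=\mathrm{id},\qquad\delta\delta'\text{ is constant on }\mathcal P.\tag{9}$$

Let $t,u$ be the highest and lowest runners of $B$, and $t',u'$ those of $B'$. The module $S^{R_{t'}}$ is simple in $B'$, hence in $B$. So $t'\in\{t,u\}$ by (4). Conjugating both blocks gives $u'\in\{t,u\}$. This leaves two cases.

**Case 1: $t'=t$ and $u'=u$.** We show that the two orders on $\mathcal I$ coincide. Suppose not, and list $\mathcal I$ decreasingly in each order. Let $I$ be the longest common initial segment. Let the next entries be $(a,i)$ for $B$ and $(b,j)$ for $B'$. Then $a\ne b$.

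If both $i,j<w-1$, then $(a,i+1)$ and $(b,j+1)$ lie in $I$ and are ordered differently by the two blocks, which is impossible. By symmetry we may assume $j=w-1$.

*Suppose $b\ne u$.* Put
$$X=\{\nu:q^+(\nu)\le\theta_a+ie\}=\{\nu:q'^+(\nu)\le\theta'_b+(w-1)e\}.$$
The two sets are equal because both consist of the $\nu$ with no pair $(c,\nu^c_1-1)$ in $I$. By Lemma 2.1(a), $X$ is a lower set for both dominance orders, and $R_b$ is maximal in $X$ for the order of $B'$. So (F1) for $B'$ shows that at most one column supported in $X$ is nonzero in row $R_b$.

In $B$, every partition dominating $R_b$ has $q^-\ge\theta_b>\theta_u$, and so is $e$-regular. The neighbour $R_b^{a,i+1}$ lies in $X$ and dominates $R_b$, by (3). Lemma 2.2 gives $\nu\in X$ with $\nu\ne R_b$ and $d_{R_b,\nu}\ne0$. The columns labelled $R_b$ and $\nu$ are both supported in $X$ and nonzero in row $R_b$. This is a contradiction.

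*Suppose $b=u$.* Since $u$ is the lowest runner of $B'$, every $(c,w-1)$ with $c\ne u$ lies in $I$. So for distinct $c,d\ne u$ and $|m|<w$, the number $\theta_c-\theta_d+me$ has the same sign in both blocks.

Let $C$ be the set of $m$ with $|m|<w$ for which $\theta_a-\theta_u+me$ has different signs in the two blocks. It consists of negative integers and contains $i-w+1$. For $\lambda$ concentrated in component $a$, formula (2) gives
$$\delta(\lambda)\delta'(\lambda)=(-1)^{\#\{x\in\lambda^a\,:\,c(x)\in C\}}.$$
This is $1$ for $\lambda^a=(w)$. It is $-1$ for $\lambda^a=(w-l,1^l)$, where $-l=\max C$. This contradicts (9).

Hence the orders coincide, and the blocks are Scopes equivalent.

**Case 2: $t'=u$ and $u'=t$.** We show that
$$|\theta_a-\theta_b|>(w-1)e\quad\text{for all }a\ne b.\tag{10}$$
By symmetry the same then holds for $B'$, and the blocks are Scopes equivalent.

Let $B^*$ be the conjugate of $B'$. Row $\lambda$ of $B$ is row $\lambda^{\mathsf t}$ of $B^*$, and $u$ is the lowest runner of both blocks. In $B$, the module $S^{R_u}$ is simple because $u=t'$, and $S^{C_u}$ is simple because $u$ is highest in the conjugate of $B$. So $S^{R_u}$ is simple in both $B$ and $B^*$. By (4), inequality (10) holds in both blocks for all pairs containing $u$.

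In both blocks, therefore,
$$U:=\{\lambda:\lambda^u=\varnothing\}=\{\lambda:q^-(\lambda)>\theta_u\}.$$
By Lemma 2.1 this is an upper set of $e$-regular partitions. By (7), $|U|=\dim L$, so it contains all the $e$-regular partitions.

The square submatrix with rows $U$ is unitriangular for the column labelling of $B$, and also for that of $B^*$. Its determinant expansion has only one nonzero term, so the two diagonals coincide. Thus column $\nu$ of $B$ is column $\nu^{\mathsf t}$ of $B^*$.

Conjugation reverses dominance, so $d_{\lambda\nu}\ne0$ implies $\lambda\unrhd'\nu$. By Lemma 2.2, any two neighbours in $U$ are ordered oppositely by $B$ and $B'$.

Take $a,b\ne u$ with $\theta_a>\theta_b$. Applying (3) with $k=w$ gives $\theta'_a<\theta'_b$. Then (3) with $k=1$ gives $R_b\rhd'R_b^{a,1}$. Hence $R_b\lhd R_b^{a,1}$, that is, $\theta_a>\theta_b+(w-1)e$. This proves (10). ∎

## 5. Recovering the block when $e=2$

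Let $e=2$ and $w\ne3$, and let $g$ be as in (6). Relabel the runners of $B'$ and change the sign of $g$ if necessary. By Proposition 3.1 we may then assume $gv_{12}=v_{12}$ and $gv_{21}=\pm v_{21}$.

Identify $L$ with the symmetric functions of degree $w$ in $(X_1-X_2)/2$. Then $\hat\pi s_{(\alpha,\beta)}=(-1)^{|\beta|}s_\alpha s_{\beta^{\mathsf t}}$. So $g$ permutes the set $\Xi$ of products $\pm s_\alpha s_\beta$ of degree $w$. Inner products of complete symmetric functions are given by
$$\sum\langle h_ih_j,h_kh_l\rangle\,y_1^iy_2^jz_1^kz_2^l=\prod_{r,s=1}^2(1-y_rz_s)^{-1/2}.$$

**Step 1: some vectors fixed by $g$.** Put $J=\lfloor w/2\rfloor$. Since $g$ permutes the terms of $v_{12}$, it permutes their projections $x_j=h_{w-j}h_j$, for $0\le j\le J$.

For $l<j$ we have $x_j-x_l=\sum_{l<r\le j}s_{(w-r,r)}$. This is not a product of two nonconstant Schur functions: both factors would have to be rows, and then $s_{(w)}$ would occur. So $x_j-x_l\in\Xi$ exactly when $j=l+1$. Hence $g$ fixes or reverses the sequence $x_0,\dots,x_J$.

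If $w$ is even, $x_J$ is the only member that is the projection of a single term, so reversal is impossible. If $w$ is odd, then $J\ge2$. Put $a_n=4^{-n}\binom{2n}n$, a log-convex sequence. Then
$$\langle x_0,x_{J-1}\rangle=a_{J+2}a_{J-1}=a_J^2\,\frac{2J(2J+1)(2J+3)}{(2J-1)(2J+2)(2J+4)}<a_J^2,$$
whereas
$$\langle x_J,x_1\rangle=\tfrac12(a_J^2+a_{J+1}a_{J-1})\ge a_J^2.$$
So reversal is again impossible, and $g$ fixes every $x_j$.

The same argument for $v_{21}$ shows that $g$ fixes all $s_{(1^{w-j})}s_{(1^j)}$ up to a common sign. This sign is $+$, since $\langle h_w,s_{(1^w)}\rangle=\binom{1/2}w\ne0$.

Thus $g$ fixes $\hat\pi s_\lambda$ for every $\lambda$ in the set $\mathcal T$ consisting of $\Sigma_{12}\cup\Sigma_{21}$ and all $(\alpha,\varnothing)$ where $\alpha$ has at most two rows or at most two columns.

Let $P,P'\in L$ be the sums of the signed columns of $B,B'$. Then $gP=\pm P'$, and $\langle P,\hat\pi s_\lambda\rangle$ has sign $\delta(\lambda)$. It follows that $\delta\delta'$ is constant on $\mathcal T$.

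**Step 2: comparing crossings.** Write $\theta_2-\theta_1=2d+1$ and $\theta'_2-\theta'_1=2d'+1$, say with $d\le d'$. For $\lambda=(\alpha,\beta)$, define elements of $\mathbb F_2[z^{\pm1}]$ by
$$A_1=\sum_{x\in\alpha}z^{c(x)},\qquad A_2=\sum_{x\in\beta}z^{-c(x)},\qquad N_\lambda=A_1+A_2+(z+z^{-1})A_1A_2.$$
By (2), changing $d$ from $m-1$ to $m$ changes $\delta(\lambda)$ exactly when $z^m$ occurs in $N_\lambda$. For $i+j=w$, direct calculation gives
$$N_{((i),(1^j))}+N_{((i,j),\varnothing)}=z^{i-1}+z^{w-1}\qquad(i\ge j),$$
$$N_{((i),(1^j))}+N_{((i-1,j+1),\varnothing)}=z^{j-1}+z^{w-1}\qquad(i\ge j+2).$$

Let $\chi$ be the indicator function of the integer interval $C=(d,d']\cap[1-w,w-1]$. Step 1 gives $\chi(m)=\chi(w-1)$ whenever $-1\le m\le w-1$ and $2m\ne w-3$. Conjugating both components replaces $z$ by $z^{-1}$, and gives the same statement for $m\mapsto\chi(-m)$.

Since $w\ne3$, both statements apply to $m=0$. So $\chi$ is constant on $[1-w,w-1]\setminus\{\pm(w-3)/2\}$.

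If the constant is $1$, both blocks satisfy (10). If it is $0$, the interval $C$ omits $0$ and has at most one element. Comparing $((w),\varnothing)$ with $((1^w),\varnothing)$ then shows that $C$ is empty. In either case the blocks are Scopes equivalent. ∎

## 6. The exception, and the proof of Theorem A

For $p=2$ and $w=3$, the three Scopes classes are represented by the cores $\varnothing,(1),(2,1)$, in $S_6,S_7,S_9$. We use the decomposition matrices in [Ja]. The first block has a Cartan invariant $16$, while those of the other two are at most $8$. So the first block is not Morita equivalent to the others.

**Proposition 6.1.** *The weight $3$ blocks of $\mathcal OS_7$ and $\mathcal OS_9$ are Morita equivalent.*

*Proof.* It suffices to treat $\mathcal O=W(\overline{\mathbb F}_2)$, with valuation $v$. Each block has five conjugate pairs of characters. Number the simple modules $0,1,2$ so that their dimensions are $14,1,20$ for $S_7$ and $48,8,160$ for $S_9$.

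| $i$ | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|
| Composition factors | $1$ | $0$ | $0,1$ | $1,2$ | $0,1,2$ |
| Partition of $7$ | $(7)$ | $(5,2)$ | $(5,1^2)$ | $(3^2,1)$ | $(4,2,1)$ |
| Content sum | 21 | 9 | 7 | 1 | 3 |
| Partition of $9$ | $(8,1)$ | $(6,3)$ | $(6,1^3)$ | $(4,3,2)$ | $(4,3,1^2)$ |
| Content sum | 27 | 15 | 9 | 3 | 1 |

The class sum $u$ of transpositions acts by the content sum, so it is a central unit in each block. Hence each block has the form $b[u]/(u^2-z)$. Here $b$ is its even part, and $z\in Z(b)$ acts by the squared content sums. The algebra $b$ is a block of the alternating group, with defect group $D_8$ and five characters $\chi_i$ decomposing as in the table.

We first determine the basic order $\Lambda$ of $b$. It has the symmetrising form $\frac18\sum n_i\chi_i$, where $(n_i)$ is $(1,14,15,21,35)$ or $(1,6,7,21,27)$.

By Erdmann's classification [Er], the Cartan matrix identifies $\Lambda/2\Lambda$ as an algebra of type $D(3\mathcal B)_1$. Compose paths from left to right. The quiver has a loop at $0$ and arrows
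$$\beta:0\to1,\qquad\gamma:1\to0,\qquad\zeta:1\to2,\qquad\eta:2\to1.$$
We have $\beta\gamma=\eta\zeta=0$, and $\beta\zeta\eta\gamma$ spans the socle at $0$.

Lift the idempotents $f_0,f_1,f_2$ and the arrows to $\Lambda$. Embed $f_0\Lambda f_0$ in $\mathcal O^3$ by $\chi_2,\chi_3,\chi_5$, and $f_2\Lambda f_2$ in $\mathcal O^2$ by $\chi_4,\chi_5$. Write
$$\beta\gamma=(0,X_3,X_5),\qquad\eta\zeta=(Y_4,Y_5).$$
Both elements lie in $2\Lambda$.

The symmetrising form takes a unit value on $\beta\zeta\eta\gamma=(0,0,X_5Y_5)$, so $v(X_5Y_5)=3$. Also $\beta\gamma/2$ is a non-unit of the local ring $f_0\Lambda f_0$. It follows that $v(X_5)=2$ and $v(Y_5)=1$.

Thus $\eta\zeta/2$ is a unit of $f_2\Lambda f_2$, and we may rescale so that $\eta\zeta=(2,2)$ and $X_5=-4$. The form is integral on $\beta\gamma/2$, and $n_3\equiv n_5\pmod4$, so $X_3\equiv4\pmod{16}$. Put
$$c=\frac{4/X_3-1}{2+X_3/2}\in\mathcal O.$$
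Multiplying $\beta$ by the unit $(1+2c)f_0+c\beta\gamma/2$ makes $\beta\gamma=(0,4,-4)$.

By self-duality, a basis of $f_0\Lambda f_0\subset\mathcal O^3$ has determinant of valuation $(2+3+3)/2=4$. So $f_0,\ \beta\gamma/2,\ \beta\zeta\eta\gamma$ is a basis. Hence $\Lambda$ is generated by the $f_i$, the arrows $\beta,\gamma,\zeta,\eta$, and $\beta\gamma/2$. The values of $\beta\gamma$ and $\eta\zeta$ determine the action of these generators in each irreducible representation, up to equivalence. So the two basic orders are isomorphic, compatibly with the numbering of the characters.

The element
$$(f_0-\beta\gamma/2)+(2\zeta\eta-f_1)+3f_2\in\Lambda$$
acts by the scalars $(-1,1,-1,3,3)$. Since $b$ has defect $3$, we have $8\mathcal O^5\subset Z(\Lambda)$. Therefore
$$x=(9/7,\,-5/3,\,9/7,\,3,\,1/3)\equiv(-1,1,-1,3,3)\pmod 8$$
is a central unit of $\Lambda$. By the table, the element $z$ for $S_9$ is $x^2$ times the element $z$ for $S_7$. So the two algebras $\Lambda[u]/(u^2-z)$ are isomorphic. ∎

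A Morita equivalence over $\mathcal O$ preserves the decomposition matrix, and related blocks are Morita equivalent. **Theorem A** now follows from §§4–5 and Proposition 6.1. ∎

## 7. Deformations of negative degree

Over a field, it remains to show that the algebra determines its decomposition matrix. From now on $\Bbbk$ is an algebraically closed field, $e\ge3$ and $w\ge1$. We impose no relation between $e$ and $\operatorname{char}\Bbbk$.

### Turner doubles

Let $Z$ be the zigzag algebra of the path with $e-1$ vertices. It is the path algebra of the doubled quiver modulo three kinds of relations: paths of length three vanish, non-closed paths of length two vanish, and closed paths of length two at the same vertex are equal. It is graded by path length, and has a symmetrising form supported in degree $2$.

Put $E=M_{2w}(Z)$, at first over $\mathbb Z$. It has a basis of matrix units times paths. Regard $E$ as a superalgebra by reducing degrees modulo $2$.

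The invariant algebra $(E^{\otimes w})^{S_w}$ has a basis of signed orbit sums. These are indexed by the multisets $\mathbf b$ of $w$ basis elements in which no odd element is repeated. Let $\eta_{\mathbf b}$ be the orbit sum multiplied by the factorials of the multiplicities of the degree $2$ elements of $\mathbf b$. The $\eta_{\mathbf b}$ span a subring, which is the Turner double [EK1, KM]. Let $T$ be its scalar extension to $\Bbbk$. From now on $Z$ and $E$ are also taken over $\Bbbk$.

We use the following properties.

- The map $T\to E^{\otimes w}$ is injective in degrees at most $3$, where no factorial exceeds $1$. Also $T_0=(E_0^{\otimes w})^{S_w}$ is a product of tensor products of classical Schur algebras.
- Let $\omega\in T_0$ be the orbit sum of the tensor product of the first $w$ diagonal matrix units. Then $\omega T\omega$ is isomorphic to the ordinary graded wreath product $W=Z^{\otimes w}\rtimes S_w$ [EK2, §1].
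- The bimodule $M=T\omega$ is the tensor space $(Z^{2w})^{\otimes w}$, and $M=M_0\otimes_{W_0}W$ as a right $W$-module. See [EK1] and [EK2, §3]. In particular, $T\to\operatorname{End}_W(M)$ is injective in degrees at most $3$.

Subscripts on Hochschild cohomology denote internal degree. A class in $HH^2(A)_{-d}$ corresponds to a graded deformation of $A$ over $\Bbbk[\epsilon]$, where $\epsilon^2=0$ and $\deg\epsilon=d$.

Two-colour the vertices of the path. In each of $A=Z,W,T$ this gives idempotents $\iota_0+\iota_1=1$ such that $\iota_aA\iota_b$ lies in degrees congruent to $a-b$ modulo $2$. Computing relative to the separable subalgebra $\Bbbk\iota_0+\Bbbk\iota_1$ shows that $HH^*(A)$ lies in even internal degrees.

**Lemma 7.1.** *The space $HH^2(W)_{<0}$ lies in degree $-2$ and has dimension at most one.*

*Proof.* We first treat $Z$. The space $HH^0(Z)$ is nonnegatively graded with degree zero part $\Bbbk$. Also $HH^1(Z)_{<0}=0$, because a derivation of degree at most $-2$ kills the generators.

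A deformation with $\deg\epsilon\ge2$ has the same components of degrees $0$ and $1$ as $Z$. It is trivial if the defining relations still hold, which is automatic when $\deg\epsilon\ge4$. Let $\deg\epsilon=2$, and write $x_i:i\to i+1$ and $y_i:i+1\to i$ for the arrows.

If $e=3$, the deformed relations are $x_1y_1x_1=c\epsilon x_1$ and $y_1x_1y_1=c'\epsilon y_1$. Computing $x_1y_1x_1y_1$ in two ways gives $c=c'$.

If $e\ge4$, the quadratic relations suffice to define $Z$. Non-closed paths of length two still vanish. At the interior vertices we have $x_iy_i-y_{i-1}x_{i-1}=c_i\epsilon1_i$. Computing $x_iy_ix_i$ in two ways gives $c_{i+1}=-c_i$. In both cases one scalar determines the class, so the assertion holds for $Z$.

Now put $A=Z^{\otimes w}$. If $g\in S_w$ has $r$ cycles, then $HH_*(A,Ag)\cong HH_*(Z)^{\otimes r}$ as bigraded spaces. Indeed, each cycle contributes a cyclic derived tensor product of copies of the diagonal bimodule $Z$. Dualising with the symmetrising forms shows that $HH^*(A,Ag)$ is $HH^*(Z)^{\otimes r}$ with internal degrees raised by $2(w-r)$.

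Thus $HH^0(A,W)$ and $HH^1(A,W)$ vanish in negative degrees. Only $g=1$ contributes to $HH^2(A,W)_{<0}$, and it contributes $w$ copies of $HH^2(Z)_{-2}$, permuted transitively by $S_w$. The standard spectral sequence [St]
$$H^i(S_w,HH^j(A,W))\Rightarrow HH^{i+j}(W)$$
now gives the result. ∎

**Lemma 7.2.** *The algebra $T$ is generated in degrees $0$ and $1$. If a graded algebra $C$ is generated in degrees $0$ and $1$, then any graded homomorphism $C\to T$ that is bijective in degrees at most $4$ is an isomorphism.*

*Proof.* View elements of $E$ as $2\times2$ matrices of $w\times w$ blocks. Write $E^{ij}$ for the block spaces and $1_1,1_2$ for the diagonal block idempotents. Put $\alpha=1_1^{\otimes w}$ and $\beta=1_2^{\otimes w}$. By the usual truncation of Schur algebras, $T_0\alpha T_0=T_0=T_0\beta T_0$.

For $y\in E_{>0}$, put $D(y)=\sum_r1^{\otimes(r-1)}\otimes y\otimes1^{\otimes(w-r)}\in T$. Let $x_1,x_2,\dots$ be the standard basis of $E_0^{21}$. Let $x^{(\mathbf m)}\in T_0$ be the sum of all tensors having $m_i$ factors $x_i$ for each $i$, and all other factors $1$. Consider the monomials
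$$\beta D(y_1)\cdots D(y_r)\,x^{(\mathbf m)}\alpha,\qquad r+|\mathbf m|=w,\tag{11}$$
where the $y_j$ are standard basis elements of $E^{21}_{>0}$, taken in a fixed order with no odd element repeated. Since $E^{21}E^{21}=0$, these are, up to sign, exactly the basis elements $\eta_{\mathbf b}$ of $\beta T\alpha$.

So $T$ is generated by $T_0$ and the $D(y)$ with $y\in E^{21}_{>0}$. Every basis element of $E_2^{21}$ is a supercommutator of elements of $E_1^{21}$ and $E_1^{11}$, and $D$ preserves supercommutators. This proves the first assertion.

For the second, identify $C$ with $T$ in degrees at most $4$. The following relations have degree at most $4$, so they hold in $C$:
$$[D(y),D(y')]=D([y,y']),\qquad D(y)^2=D(y^2)\ \ (y\text{ odd}),$$
$$g^{\otimes w}D(y)=D(gyg^{-1})g^{\otimes w}\ \ (g\in E_0^\times).$$
Let $U\subset C$ be the subalgebra generated by all $D(y)$. Then $C=UT_0$, and $U$ is spanned by the ordered monomials without odd repetitions in any ordered homogeneous basis of $E_{>0}$.

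The space $T_0$ is spanned by the $g^{\otimes w}$ with $g$ in any Zariski dense subset of $E_0$. Use the invertible elements
$$g=\begin{pmatrix}*&0\\0&1\end{pmatrix}(1+x)\begin{pmatrix}1&*\\0&*\end{pmatrix},\qquad x\in E^{21}_0.$$
The first factor normalises $U$ and is absorbed by $\beta$. The last is absorbed by $\alpha$. So $\beta C\alpha$ is the sum of the spaces $\beta U(1+x)^{\otimes w}\alpha$.

For each $x$, order a basis according to the decomposition
$$E_{>0}=E^{11}_{>0}\oplus E^{21}_{>0}\oplus\{y\in E_{>0}:y(1+x)1_1=0\}.$$
We have $\beta D(y)=0$ on the first summand, and $D(y)(1+x)^{\otimes w}\alpha=0$ on the third. Expanding $(1+x)^{\otimes w}$ shows that $\beta C\alpha$ is spanned by monomials as in (11), at first with no condition on $r+|\mathbf m|$.

Conjugation by $(1_1+z1_2)^{\otimes w}$, for $z\in\Bbbk^\times$, multiplies such a monomial both by $z^{r+|\mathbf m|}$ and by $z^w$. So the monomial vanishes unless $r+|\mathbf m|=w$.

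Hence $\beta C\alpha\to\beta T\alpha$ is injective. Since $\alpha$ and $\beta$ each generate the unit ideal, $C\to T$ is injective. It is surjective by the first assertion. ∎

**Proposition 7.3.** *The space $HH^2(T)_{<0}$ lies in degree $-2$ and has dimension at most one.*

*Proof.* By parity and Lemma 7.1, it suffices to show that restriction $HH^2(T)_{-d}\to HH^2(W)_{-d}$ is injective for $d\ge2$.

Let $\tilde T$ be a graded deformation with $\deg\epsilon=d$, so that $\tilde T_i=T_i$ for $i\le1$. Suppose $\omega\tilde T\omega$ is the trivial deformation $W[\epsilon]$. Multiplication gives a map
$$M[\epsilon]=M_0\otimes_{W_0}W[\epsilon]\to\tilde T\omega.$$
Both sides are free over $\Bbbk[\epsilon]$, and the map is bijective modulo $\epsilon$, so it is bijective. We obtain a graded $\Bbbk[\epsilon]$-algebra homomorphism
$$\varrho:\tilde T\to\operatorname{End}_W(M)[\epsilon]$$
lifting the natural one.

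The algebra $\operatorname{End}_W(M)$ is nonnegatively graded. So $\varrho$ maps $\tilde T_0$ and $\tilde T_1$ into $\operatorname{End}_W(M)$, and likewise the $\Bbbk$-subalgebra $C$ that they generate.

If a homogeneous element $\epsilon x$ lies in $C$, then $x$ must therefore act as zero on $M$. So $x=0$ or $\deg x\ge4$. Thus the surjection $C\to T$ is bijective in degrees at most $4$. By Lemma 7.2 it is an isomorphism, and so $\tilde T$ is trivial. ∎

## 8. The decomposition matrix is a Morita invariant over a field

A **smoothing** of a finite-dimensional $\Bbbk$-algebra $A$ is a $\Bbbk[[t]]$-algebra $\tilde A$, free of finite rank, with an identification $\tilde A/t\tilde A=A$ and with split semisimple generic fibre.

Each simple module $S$ of the generic fibre defines a functional $[Af]\mapsto\dim\tilde fS$ on $K_0(\operatorname{proj}A)$, where $\tilde f$ lifts the idempotent $f$. These functionals are the rows of the decomposition matrix. Call $A$ **determinate** if all its smoothings give the same multiset of functionals.

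Semisimple algebras are determinate. So are products of determinate algebras, since central idempotents lift to central idempotents.

Determinacy is also a derived invariant. By Rickard [Rk], a tilting complex over $A$ with endomorphism algebra $A'$ lifts to a tilting complex over any smoothing $\tilde A$, and its endomorphism algebra is a free lift of $A'$. The generic fibres are derived equivalent, so this lift is a smoothing. Under the fixed isomorphism of Grothendieck groups, the functionals correspond up to individual signs. Positivity on projective modules determines those signs.

**Theorem 8.1.** *For every $e\ge3$, every level one cyclotomic KLR algebra $R^{\Lambda_0}_\gamma$ of the cyclic quiver with $e$ vertices is determinate.*

We take the standard parameters $Q_{i,i+1}(u,v)=u-v$ and use three known results.

- The nonzero $R^{\Lambda_0}_\gamma$ are indexed by the residue contents $\gamma$ of partitions. Those of equal weight are derived equivalent, by [CR, Theorem 6.4] applied to the categorification of [KK]; see also [Ro]. Those of weight $0$ are matrix algebras.
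- In weight $w\ge1$, one of them, a RoCK block $R$, is graded Morita equivalent to $T$ [EK2, Theorem A]. This holds over $\mathbb Z$, and hence over any $\Bbbk$.
- Cyclotomic KLR algebras with homogeneous parameters in a graded polynomial ring $\Bbbk[\hbar]$ are free of finite rank over that ring [KK, §4].

*Proof.* We induct on $w$, for all $e\ge3$ at once. We may assume $w\ge1$, and it suffices to show that $T$ is determinate.

**Step 1: filtered deformations.** A *filtered deformation* of $T$ is an associative product $m_0+m_1+m_2+\cdots$ on the space $T$, where $m_0$ is the given product and $m_j$ has degree $-j$. It contains $T_0$ as a unital subalgebra.

If two such products first differ in $m_j$, their difference there is a Hochschild cocycle. If it is a coboundary, a change of coordinates $1+u$ with $\deg u=-j$ removes it. Rescaling each $T_i$ by $c^i$ multiplies $m_2$ by $c^{\pm2}$.

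By Proposition 7.3, every filtered deformation is therefore isomorphic either to $T$ or to an *essential* one, meaning one with $m_1=0$ and $[m_2]\ne0$. Moreover, any two essential deformations are isomorphic by a map that is the identity on $T_0$.

**Step 2: some filtered deformation is determinate.** Deform $R$ over $\Bbbk[\hbar]$, with $\deg\hbar=2$, by putting
$$Q_{i,i+1}(u,v)=u-v+\delta_{i,-1}\hbar,$$
where $\delta_{i,-1}$ is the Kronecker delta. Lift the graded progenerator defining $T$, take its endomorphism algebra, and set $\hbar=1$. This gives a filtered deformation $T^\flat$ of $T$ that is Morita equivalent to $R_{\hbar=1}$.

We identify $R_{\hbar=1}$ by Webster's unfurling argument [We]. It is a product of cyclotomic quotients of central completions of the affine KLR algebra. In such a completion, refine each idempotent $e(\mathbf i)$ according to the eigenvalues $u_r\in\Bbbk$ of the polynomial generators $y_r$. The strands are then labelled by pairs $(i_r,u_r)$.

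In the faithful polynomial representation [Ro], $\psi_re(\mathbf i)$ acts as follows, where $s_r$ interchanges strands $r$ and $r+1$:

- as a divided difference if $i_{r+1}=i_r$;
- as $s_rQ_{i_r,i_{r+1}}(y_r,y_{r+1})$ if $i_{r+1}=i_r+1$;
- as $s_r$ otherwise.

In the completion, $y_r-y_{r+1}$ is invertible unless $u_r=u_{r+1}$. Similarly, $Q_{i,i+1}(y_r,y_{r+1})$ is invertible unless $u_{r+1}=u_r+\delta_{i,-1}$. Whenever the relevant factor is invertible, the generator may be replaced by $s_r$. In the variables $y_r-u_r$, we obtain exactly the generators of the completed KLR algebra of the quiver
$$(i,u)\longrightarrow(i+1,\,u+\delta_{i,-1}),$$
with standard parameters.

The cyclotomic ideal becomes the level one ideal at the vertex $(0,0)$. Sequences containing a vertex from another connected component vanish, because the first such vertex can be moved to the front by invertible crossings.

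In characteristic $p$, the component of $(0,0)$ is a cycle of length $ep$. The factors of $R_{\hbar=1}$ are then indexed by $ep$-residue contents of partitions of $e$-weight $w$. They have weight at most $w/p<w$, so they are determinate by induction. In characteristic $0$, the component is an infinite line and the factors are matrix algebras. In both cases $T^\flat$ is determinate.

If $T^\flat\cong T$, we are done. Otherwise, by Step 1, we may take $T^\flat$ to be essential.

**Step 3: every smoothing of $T$ rescales to a smoothing of $T^\flat$.** The argument is in the style of Langton's semistable reduction.

Let $\tilde T$ be a smoothing. Choose a $\Bbbk[[t]]$-linear identification $\tilde T=T[[t]]$ lifting the identity. Write the product as $\sum_{j\in\mathbb Z}m_j(t)$, with $m_j$ of degree $-j$, and put
$$s=\min_{j>0}\frac{\operatorname{ord}_t m_j}{j}\in(0,\infty].$$
For rational $r$ with $0<r\le s$, and suitable $N$, consider the lattice
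$$\Lambda_r=\bigoplus_it^{-ri}\,T_i[[t^{1/N}]]\ \supset\ \tilde T.$$
In the rescaled basis its product is $\sum_jt^{-rj}m_j(t)$. This is integral, so $\Lambda_r$ is an order.

Its discriminant for the reduced trace has valuation
$$\operatorname{ord}_t\operatorname{disc}\tilde T-2r\sum_ii\dim T_i\ \ge0.$$
The discriminant of $\tilde T$ is nonzero, so $s$ is bounded independently of the identification. The denominators of $s$ are also bounded, so $s$ takes only finitely many values.

The reduction of $\Lambda_s$ is a filtered deformation $\sum_{j\ge0}\bar m_j$ of $T$. Let $j$ be the least positive index with $\bar m_j\ne0$. Then $sj$ is a positive integer. Choose the identification so that $(s,j)$ is lexicographically maximal.

Suppose $\bar m_j$ is the coboundary of a map $u$ of degree $-j$. Change the identification by $1\pm t^{sj}u$. In the rescaled basis this is $1\pm u$, so it preserves $\Lambda_s$. For the appropriate sign it removes $\bar m_j$ without changing the earlier terms. This increases $(s,j)$, a contradiction.

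So $[\bar m_j]\ne0$, and $j=2$ by Proposition 7.3. By Step 1, $\Lambda_s$ is a smoothing of $T^\flat$, through an identification that is the identity on $T_0$.

Every indecomposable projective $T$-module is $Tf$ for an idempotent $f\in T_0$. A lift $\tilde f\in\tilde T$ lies in $\Lambda_s$ and reduces there to $f\in T_0\subset T^\flat$. The generic fibres of $\tilde T$ and $\Lambda_s$ agree up to scalar extension. So the multiset of functions $f\mapsto\dim\tilde fS$ can be computed from a smoothing of the determinate algebra $T^\flat$. It is therefore independent of $\tilde T$. ∎

**Proof of Theorem B.** The implication $3\Rightarrow1$ is [Sc, Jo] together with the sign twist. The implication $2\Rightarrow3$ was proved in §§4–5.

For $1\Rightarrow2$, extend scalars to $\Bbbk=\overline F$. By [BK], the blocks are level one cyclotomic KLR algebras, so they are determinate by Theorem 8.1. The Hecke algebra over $\Bbbk[[t]]$ with parameter $\xi+t$ gives a smoothing of each block, whose functionals are the rows $(d_{\lambda\nu})_\nu$. A Morita equivalence transports this smoothing of $B'$ to a second smoothing of $B$. Hence the two decomposition matrices agree. ∎
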